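\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\T{\mathbb T}\def\E{\mathbb E}
\def\P{\mathcal P}\def\V{\mathcal V}\def\N{\mathcal N}\def\D{\mathcal D}
\def\K{\mathcal K}\def\En{\mathcal E}\def\G{\mathcal G}\def\J{\mathcal J}
\def\pa{\partial}\def\var{\varepsilon}\def\th{\vartheta}
\def\<{\langle}\def\>{\rangle}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Lim}{Lim}
\newtheorem{Thm}{Theorem}\newtheorem{Lem}[Thm]{Lemma}\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}\newtheorem{Rk}[Thm]{Remark}
\numberwithin{equation}{section}
\def\thepart{\Roman{part}}

\begin{document}
\title{Hypocoercivity and Fourier's law for anharmonic chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the nonlinear heat equation from a pinned chain of anharmonic oscillators with an energy-conserving noise that acts on the momenta only. The conductivity is given by the Green--Kubo formula, which is shown to converge. No smallness is required of the anharmonicity, the co-existing noise or the temperature variations. The key is a Liouville theorem for the infinite chain, in which hypocoercivity replaces the sector condition of the nongradient method.
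\end{abstract}
\maketitle

\section*{Introduction}

A chain of oscillators is the simplest model of a solid that conducts heat. On large scales, its temperature is expected to obey
\[ \pa_t\,\bar e(T)=\pa_u\bigl(\kappa(T)\,\pa_uT\bigr), \]
where $\bar e(T)$ is the energy per oscillator at equilibrium. Deducing this from the microscopic dynamics is the problem of {\bf Fourier's law}~\cite{BLR}. For purely Hamiltonian chains it is out of reach. A classical compromise is to add a noise that stirs the momenta and preserves the energy. The negative of the generator then has the form $A^*A+B$ studied in Villani's memoir~\cite{Vi}, one of whose motivations was precisely heat conduction in chains.

Earlier work can be sorted into three groups.
\smallskip

- For {\bf chains between two heat baths}, hypocoercivity and related methods give rates of convergence and functional inequalities; see~\cite[Part~I]{Vi}, and~\cite{Lu} for recent results on weakly anharmonic chains. They do not identify a macroscopic equation.
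\smallskip

- For {\bf harmonic chains with conservative noise}, Fourier's law goes back to Bernardin and Olla~\cite{BO05}, whose noise we use. Hydrodynamic limits are studied in~\cite{Be,KOS}. These works rely on an explicit decomposition of the energy current, which is lost when the forces are nonlinear.
\smallskip

- For {\bf anharmonic chains with conservative noise}, there are results on the Green--Kubo integral~\cite{BBO,BO11} and on weak coupling limits~\cite{LO}. Varadhan's nongradient method~\cite{Va} requires a {\em sector condition}, meaning that the noise dominates the Hamiltonian part. This fails when the noise ignores the positions. Olla and Sasada~\cite{OS} restored it by letting the noise act on the positions too, and obtained the linearized heat equation for equilibrium fluctuations.
\smallskip

The {\bf goal of this paper} is to prove the nonlinear heat equation for anharmonic chains in which $\dot q=p$ holds exactly. To our knowledge this is the first such result. We treat convex potentials with bounded Hessians, as in the discussion in~\cite{Vi}, under a condition at infinity.

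There are three parts. Part~I states the results. Part~II is linear: it shows that, at first order, the infinite chain has only one way to carry a steady current. Part~III deduces the heat equation, far from equilibrium. Some classical tools are gathered in an Appendix.

\part{The problem and the results}

\section{Notation}

\subsection{The chain}
A configuration is $\eta=(q_x,p_x)_x$, with $q_x,p_x\in\R$ and $x$ in $\Z/N\Z$ or in $\Z$. Let $r_x=q_{x+1}-q_x$ and
\[ e_x=\frac{p_x^2}2+U(q_x)+V(r_x),\qquad \V=\sum_x\bigl(U(q_x)+V(r_x)\bigr). \]
We write $\pa_x=\pa/\pa q_x$, $\V_x=\pa_x\V$, $\V_{xy}=\pa_x\pa_y\V$. The potentials $U,V\in C^\infty(\R)$ vanish at $0$ together with their first derivatives. Our assumptions are:
\smallskip

{\bf (H1)} All derivatives of $U,V$ of order at least $2$ are bounded, $U''\geq c>0$ and $V''\geq0$.

{\bf (H2)} As $|s|\to\infty$, either $V'(s)=o(|s|)$, or both $U''(s)$ and $V''(s)$ have limits.
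\smallskip

\noindent For instance, each potential may be $s^2/2+\lambda(\sqrt{1+s^2}-1)$ with any $\lambda\geq0$. Assumption (H1) is always in force. Given $\gamma>0$, the generator is
\begin{gather*}
L=B+\gamma S,\qquad B=\sum_x(p_x\pa_x-\V_x\pa_{p_x}),\\
S=\sum_xY_x^2,\qquad Y_x=p_x\pa_{p_{x+1}}-p_{x+1}\pa_{p_x}.
\end{gather*}
On $\Z/N\Z$ it defines a diffusion $(\eta_t)$ that preserves $\sum e_x$. One computes $Sp_x=-2p_x$ and
\begin{gather}
Le_x=J_{x-1}-J_x,\qquad J_x=j_x-\gamma(p_{x+1}^2-p_x^2),\label{cons}\\
j_x=-p_{x+1}V'(r_x)=Y_x\bigl(p_xV'(r_x)\bigr),\qquad p_x^2-p_{x+1}^2=Y_x(p_xp_{x+1}).\label{jY}
\end{gather}

\subsection{Gibbs measures}
Let $\mu_T^N\propto\exp(-\sum e_x/T)\,d\eta$ be the Gibbs measure on $\Z/N\Z$. Let $\mu_T$ be its counterpart on $\Z$, with $\mu_0=\delta_0$. For these measures $B$ and $Y_x$ are antisymmetric. We put $\bar g(T)=\int g\,d\mu_T$ and $\bar e=\bar e_0$. The standard facts we need are listed in Appendix~\ref{appG}.

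\subsection{Local functions}
The shift is $(\tau\eta)_x=\eta_{x+1}$, and $\tau g=g\circ\tau$. A function is {\em local} if it depends on finitely many sites. Let $\P$ be the space of local functions that are polynomial in $p$, with coefficients that are smooth in $q$ and have all derivatives of polynomial growth.

For $h\in\P$, let $\hat h(\th)$ be the average of $h$ over independent centered Gaussian momenta of variance $\th$. It is a function of $q$ and a polynomial in $\th$. Set
\[ \P_0=\{h\in\P;\ \hat h\equiv0\}. \]
Let $I$ be an interval and $S_I=\sum_{x,x+1\in I}Y_x^2$. On polynomials in $p_I$ of a given degree, $S_I$ is symmetric, and its kernel consists of functions of $|p_I|^2$. So if $h\in\P$ has zero mean on the spheres $|p_I|={\rm const}$, then $h=S_Iu$ for some $u\in\P$ with the same property. When $h$ involves no momentum outside $I$, this property is equivalent to $h\in\P_0$. In particular $\P_0=\sum_xY_x\P$.

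For a function $k$ of one variable, $g_k(p_0,p_1)$ denotes the solution of
\[ Y_0g_k=k(p_0)-k(p_1) \]
with zero mean on circles. Explicitly, $g_k=\frac1{2\pi}\int_0^{2\pi}\theta\,e^{\theta Y_0}[k(p_0)-k(p_1)]\,d\theta$. It is smooth, bounded or polynomial if $k$ is.

\section{Main theorems}

Let $\J=\sum_xj_x$.

\begin{Thm}[Green--Kubo formula]\label{thmGK}
Assume {\rm (H1)}. For every $T>0$ the joint limit
\[ \kappa(T)=\gamma+\lim_{N\to\infty,\ \lambda\downarrow0}\ \frac1{NT^2}\int_0^\infty e^{-\lambda t}\,\E_{\mu^N_T}\bigl[\J(\eta_t)\J(\eta_0)\bigr]\,dt \]
exists. The function $\kappa$ is continuous, and $\gamma\leq\kappa\leq\gamma+C/\gamma$ with $C=C(U,V)$. Moreover $\kappa>\gamma$ everywhere, unless $V\equiv0$.
\end{Thm}

Define $\K:\R_+\to\R_+$ by $\K(\bar e(T))=\int_0^T\kappa$. It is increasing and bi-Lipschitz. Let $\T=\R/\Z$, and let $\En_0$ be a finite nonnegative measure on $\T$. By the theory of gradient flows in $H^{-1}$~\cite{Br}, the equation
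\begin{equation}\label{heat}
\pa_t\En=\pa_u^2\K(\En),\qquad \En|_{t=0}=\En_0,
\end{equation}
has a unique solution $\En\geq0$ in $C(\R_+;H^{-1}(\T))\cap L^2_{\rm loc}([0,\infty)\times\T)$. With $\En=\bar e(T)$, this is the heat equation of the Introduction.

\begin{Thm}[Heat equation]\label{thmheat}
Assume {\rm (H1)} and {\rm (H2)}, and let $\gamma>0$. Set
\[ \pi^N_t=\frac1N\sum_xe_x(\eta_{N^2t})\,\delta_{x/N}. \]
Assume that the relative entropy of the law of $\eta_0$ with respect to $\mu^N_1$ is $O(N)$, and that $\pi^N_0\to\En_0$ weakly, in probability. Then for every $t\geq0$,
\[ \pi^N_t\longrightarrow\En_t\qquad\text{weakly, in probability,} \]
where $\En$ solves~\eqref{heat}.
\end{Thm}

\begin{Rk}
The initial law need not be close to a local equilibrium. Assumption (H2) is used only to control very large energies, in Step~5 of the proof of Proposition~\ref{propF}.
\end{Rk}

\subsection*{Heuristics and strategy}
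At times of order $N^2$, the law of the chain should look locally like $(1+\Phi/N)\mu_T$, with $L^*\Phi=0$. The current is carried by $\Phi$. The entropy production bounds each $Y_x\Phi$ in $L^2$, and gives no other information. So Fourier's law amounts to a uniqueness statement: if $\Phi$ carries no temperature gradient, then $Y_x\Phi=0$.

As for Liouville theorems in homogenization~\cite{GNO}, we combine a growth estimate with a localized energy estimate. In a box of size $n$, a temperature gradient would give $\|\Phi\|\simeq n^{3/2}$. We show that without it
\begin{equation}\label{plan}
\|\Phi\|=o(n^{3/2}),\qquad\text{while}\qquad n^2\,\|Y_0\Phi\|^2\lesssim\sqrt n\,\|Y_0\Phi\|\,\|\Phi\|+o(1).
\end{equation}
The first estimate must control the dependence of $\Phi$ on the positions, which the noise does not see. This is where hypocoercivity enters. The second needs a cutoff that almost commutes with $B$. We shall use a resolvent, rather than a conditional expectation.

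\part{The linear theory}

In this part $T>0$ is fixed and $\mu=\mu_T$. The symbols $\E$, $\<\cdot,\cdot\>$, $\|\cdot\|$ refer to $L^2(\mu)$. Constants $C$ may depend on $T,\gamma,U,V$.

\section{A Liouville theorem}

The function $\Phi$ above is only formal. What makes sense is the linear form $h\mapsto\E[\Phi h]$ on $\P_0$.

\begin{Def}
A {\em steady perturbation} of $\mu$ is a linear form $\ell$ on $\P_0$ such that

(i) $\ell(\tau h)=\ell(h)$ for all $h\in\P_0$;

(ii) $|\ell(Y_0g)|\leq C_\ell\|g\|$ for all $g\in\P$;

(iii) $\ell(LF)=0$ whenever $F\in\P$ and $LF\in\P_0$.
\end{Def}

By (i) and (ii) there is $\xi\in L^2(\mu)$ such that $\ell(Y_xg)=-\E[\xi_xg]$, where $\xi_x=\tau^x\xi$. By (iii), $\ell$ extends to $\P_0+L\P$ through $\ell(h+LF)=\ell(h)$. We call
\[ \ell(p_1^2-p_0^2)=\E[\xi\,p_0p_1] \]
the {\em temperature gradient} of $\ell$.

\begin{Thm}\label{thmL}
A steady perturbation with zero temperature gradient vanishes identically.
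\end{Thm}

The proof occupies the next three sections.

\section{Growth in the momentum variables}

\begin{Lem}\label{lemk}
Let $\ell$ be a steady perturbation. If $k(p_0)\in L^2(\mu)$, then $\E[\xi g_k]=\bar k'(T)\,\E[\xi p_0p_1]$, where $\bar k$ is the mean of $k(p_0)$.
\end{Lem}

\begin{proof}
Since $\bar k'(T)=\E[k(p_0)(p_0^2-T)]/2T^2$, both sides are continuous in $k\in L^2$. So we may assume that $k$ is a polynomial. Write
\[ \bar k(\th)=\bar k(T)+(\th-T)\bigl(\bar k'(T)+\bar f(\th)\bigr), \]
where $f$ is a polynomial with $\bar f(T)=0$. For $n\geq3$,
\[ k(p_0)-\bar k(T)-(p_0^2-T)\bigl(\bar k'(T)+f(p_n)\bigr)\in\P_0 . \]
Applying $\ell\circ(\tau-1)$ and using (i), we find
\begin{multline*}
\E[\xi g_k]-\bar k'(T)\E[\xi p_0p_1]\\
=\E[\xi\,p_0p_1f(p_{n+1})]+\E[\xi\,g_f\,(p_{-n}^2-T)].
\end{multline*}
On the right, $\xi$ is tested against two bounded orthogonal sequences. Both terms tend to $0$ as $n\to\infty$.
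\end{proof}

From now on, until the end of Section~\ref{seccomm}, $\ell$ is a steady perturbation with zero temperature gradient.

\begin{Prop}\label{propp}
There is a nonincreasing function $\delta(n)\to0$ such that
\[ |\ell(h)|\leq\delta(n)\,n^{3/2}\|h\| \]
whenever $h\in\P_0$ involves only the momenta of an interval of length at most $n$ (and any positions).
\end{Prop}

\begin{proof}
We use the spectral gap of Kac's model~\cite{Ja,CCL}, which equals $\frac{n+2}{2n(n-1)}$ for $n$ particles. It implies that if $u\in L^2(\mu)$ has zero mean on the spheres $|p_I|={\rm const}$, then
\begin{equation}\label{kac}
\|u\|^2\leq2|I|\,\sup_O\|u\circ O-u\|^2,
\end{equation}
where $O$ runs over the rotations of the planes $(p_x,p_y)$, $x,y\in I$.

Such a rotation is a product of at most $2|I|$ orthogonal maps of neighboring pairs $(p_x,p_{x+1})$. Each of these moves $u\in\P$ by at most $2\|Y_xu\|$. So $S_I$ has a spectral gap. Writing $h=S_Iu$, we see that $\ell$ is $L^2$-bounded on the functions $h\in\P$ with zero spherical mean in $p_I$. Let $\Psi_I\in L^2(\mu)$, with zero spherical mean, represent it there. We must show that $\|\Psi_I\|=o(|I|^{3/2})$.

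For an orthogonal map $O$ of the variables $p_I$, let $c_O=\Psi_I\circ O-\Psi_I$. Since $\E[c_Og]=\ell(g\circ O^{-1}-g)$ for $g\in\P$, the function $c_O$ does not depend on $I$, and is covariant under shifts. Also $c_{OO'}=c_O\circ O'+c_{O'}$.

Let $s_x$ exchange $p_x$ and $p_{x+1}$. Put $O_m=s_{m-1}\cdots s_0$ and $\Theta=\tau s_0$. By induction $\tau^iO_i=\Theta^i$, whence
\[ c_{O_m}=\sum_{i=0}^{m-1}c_{s_0}\circ\Theta^i. \]
The map $\Theta$ preserves $\mu$. It fixes $p_0$, acts as a Bernoulli shift on the other momenta, and as the ergodic shift on the positions. So its invariant functions are the functions of $p_0$. By Lemma~\ref{lemk}, $\E[c_{s_0}k(p_0)]=\ell(k(p_1)-k(p_0))=0$ for every polynomial $k$. The mean ergodic theorem gives $\|c_{O_m}\|=o(m)$.

A rotation of $(p_0,p_{m+1})$ has the form $O=O_m^{-1}O'O_m$, with $O'$ a rotation of $(p_m,p_{m+1})$. So $\|c_O\|\leq2\|c_{O_m}\|+2\|\Psi_{\{0,1\}}\|=o(m)$. The conclusion follows from~\eqref{kac}.
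\end{proof}

\section{The hypocoercive estimate}

Let $\Lambda'\subset\Lambda\subset\Lambda^+$ be the intervals $|x|\leq n-1$, $|x|\leq n$, $|x|\leq n+1$. The next statement is the first half of~\eqref{plan}.

\begin{Prop}\label{prophypo}
There is $\Phi\in L^2(\mu)$, depending only on the sites of $\Lambda$, with $\|\Phi\|\leq C\delta(n)n^{3/2}$, such that
\[ \E[\Phi\,(h+LF)]=\ell(h) \]
for all $h\in\P_0$ depending on the sites of $\Lambda$ and all $F\in\P$ depending on the sites of $\Lambda'$.
\end{Prop}

\begin{Rk}
We shall trade a function of the positions for a function of the momenta by means of the test function $p\cdot\nabla u$. This is the auxiliary operator of H\'erau~\cite{He} and Dolbeault--Mouhot--Schmeiser~\cite{DMS}. Since the noise conserves kinetic energy, the trade leaves a remainder proportional to the fluctuation of the temperature. We measure that fluctuation in a distant block, where it is small, and iterate.
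\end{Rk}

\begin{proof}[Proof of Proposition~\ref{prophypo}]
Here $\nabla$ and $\Delta$ act on $q_\Lambda$. The two positions $q_{\pm(n+1)}$ are parameters, and $\nabla_b$ is the gradient with respect to them. A {\em field} is a family $v=(v_x)_{x\in\Lambda}$ of functions of $q_{\Lambda^+}$ that belong to $\P$. Define
\begin{gather*}
\dv_\th v=\sum_{x\in\Lambda}(\th\pa_x-\V_x)v_x,\qquad \D=\dv_T\nabla,\qquad F_v=\sum_{x\in\Lambda}p_xv_x,\\
\|g\|_*=\|g\|+\|\nabla_bg\|,\qquad \|v\|_{1}=\|v\|_*+\|\nabla v\|.
\end{gather*}
Then
\begin{equation}\label{LFv}
LF_v=\dv_Tv+\sum_{x\in\Lambda,\,y\in\Lambda^+}(p_xp_y-T\delta_{xy})\,\pa_yv_x-2\gamma F_v,
\end{equation}
and so $\widehat{LF_v}(\th)=\dv_\th v$.

Let $\G$ be the space of those $g\in\P$, depending on $p_\Lambda$ and $q_{\Lambda^+}$, such that $\hat g(\th)=\dv_\th w(\th)$ for some field $w(\th)$ polynomial in $\th$. We call $w$ a {\em flux} of $g$. A function $g=h+LF$ as in the statement belongs to $\G$, with flux $w_x=\widehat{\pa_{p_x}F}$, and $\|g\|_*=\|g\|$. By the Riesz theorem, it suffices to show that $\G\subset\P_0+L\P$ and
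\begin{equation}\label{goal}
|\ell(g)|\leq C\delta(n)\,n^{3/2}\,\|g\|_*\qquad(g\in\G).
\end{equation}

{\bf Step 1:} {\em An operator on $\G$.}
Let $g\in\G$ have flux $w$. Lemma~\ref{lemH} gives $w(T)=\nabla u+\curl_T\psi$, so that $\D u=\hat g(T)$. Bochner's identity reads
\[ \|\D u\|^2=T^2\|\nabla^2u\|^2+T\,\E[\nabla u\cdot(\nabla^2\V)\nabla u]. \]
Apply it to $u$, and then to $\pa_yu$ for $|y|=n+1$, noting that $\D\pa_yu=\pa_y\hat g(T)+\sum_{x\in\Lambda}\V_{xy}\pa_xu$. Since $\nabla^2\V\geq c$, we obtain, uniformly in $n$,
\begin{equation}\label{boch}
\|\nabla u\|_*+\|\nabla^2u\|_*\leq C\|g\|_*,\qquad \|LF_{\nabla u}\|\leq C\|g\|_* .
\end{equation}
The second bound follows from the first and~\eqref{LFv}.

Let $P_k$ be the polynomial in $|p_\Lambda|^2$ such that $\hat P_k=(\th-T)^k$. The $P_k$ are multiples of the Laguerre polynomials. They are orthogonal, and $\|P_k\|^2=T^{2k}\big/\binom{k+a-1}k$ with $a=|\Lambda|/2$. Thus $\|P_{k-1}\|\leq C\sqrt n\,\|P_k\|$. If $\hat g=\sum_kg^{[k]}(q)(\th-T)^k$, the spherical mean of $g$ is $\sum_kg^{[k]}P_k$. Define
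\[ g'=\sum_{k\geq1}g^{[k]}P_{k-1}-\Delta u. \]
Since $|\Delta u|\leq|\Lambda|^{1/2}|\nabla^2u|$, we have
\begin{equation}\label{gprime}
\|g'\|_*\leq C\sqrt n\,\|g\|_*,\qquad \hat g=\dv_\th\nabla u+(\th-T)\,\widehat{g'}.
\end{equation}
As $\dv_\th\curl_\th=0$, the function $g'$ lies in $\G$, with flux
\[ w'(\th)=\frac{w(\th)-\nabla u-\curl_\th\psi}{\th-T}
=\frac{w(\th)-w(T)}{\th-T}-\Bigl(\sum_{y\in\Lambda}\pa_y\psi_{xy}\Bigr)_{x\in\Lambda}. \]

Iterating from $g^{(0)}=g$, we get functions $g^{(m)}$, $u^{(m)}$ and fluxes $\sum_{k\leq d}(\th-T)^kw^{(m)}_k$, whose degree $d$ does not grow. By~\eqref{gprime} and Lemma~\ref{lemH},
\begin{equation}\label{iter}
\|g^{(m)}\|_*\leq(C\sqrt n)^m\|g\|_*,\qquad \|w^{(m)}_k\|_1\leq M^{m+1},
\end{equation}
where $M$ may depend on $n$ and $w$, but not on $m$.
\medskip

{\bf Step 2:} {\em Distant thermometers.}
Let $I_1,I_2,\ldots$ be successive intervals starting at $n+2$, with $|I_m|=4^mn$, separated by single sites. Put
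\[ Z_m=\frac1{|I_m|}\sum_{y\in I_m}(p_y^2-T),\qquad \Pi_m=Z_1\cdots Z_m,\qquad\Pi_0=1. \]
Then
\begin{equation}\label{Pim}
\hat\Pi_m=(\th-T)^m,\qquad \|\Pi_m\|=(2T^2/n)^{m/2}\,2^{-m(m+1)/2}.
\end{equation}
No $Y_x$ acts on both $F_v$ and $\Pi_m$, so $L(\Pi_mF_v)=\Pi_mLF_v+F_vL\Pi_m$. The last term is odd in $p_\Lambda$, and so belongs to $\P_0$. Moreover
\begin{equation}\label{LPi}
\|F_vL\Pi_m\|\leq Cm\,\|\Pi_m\|\,\|v\|.
\end{equation}
Indeed $L\Pi_m=\sum_i(LZ_i)\prod_{l\neq i}Z_l$. The term $SZ_i$ is $2/|I_i|$ times a signed sum of four squared momenta. The term $BZ_i$ equals $-2|I_i|^{-1}\sum_{y\in I_i}p_y\V_y$. Its summands are orthogonal, and $\|v\,\V_y\|\leq C\|v\|$ by~\eqref{force}, because $v$ does not depend on $q_y$.
\medskip

{\bf Step 3:} {\em Summation.}
The function
\[ \rho_m=\Pi_mg^{(m)}-\sum_{k\leq d}L\bigl(\Pi_{m+k}F_{w^{(m)}_k}\bigr) \]
lies in $\P_0$. So $\ell(\Pi_mg^{(m)})=\ell(\rho_m)$ is well defined. By Proposition~\ref{propp} and \eqref{LFv}, \eqref{iter}--\eqref{LPi}, it is at most $M_1^{m+1}2^{-m(m+1)/2}$ in absolute value, with $M_1$ independent of $m$. Hence it tends to $0$ as $m\to\infty$.

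Next, by~\eqref{gprime}, the function
\[ h_m=\Pi_mg^{(m)}-\Pi_{m+1}g^{(m+1)}-L\bigl(\Pi_mF_{\nabla u^{(m)}}\bigr) \]
lies in $\P_0$. It involves the momenta of an interval of length $C4^mn$. By \eqref{boch} and \eqref{iter}--\eqref{LPi},
\[ \|h_m\|\leq C^{m+1}(m+1)\,2^{-m(m+1)/2}\,\|g\|_*, \]
where $C$ is now independent of $n$, since the powers of $\sqrt n$ cancel. As $\ell(g)=\sum_m\ell(h_m)$, Proposition~\ref{propp} yields~\eqref{goal}.
\end{proof}

\section{Commutators and proof of Theorem~\ref{thmL}}\label{seccomm}

Let $\Phi$ be given by Proposition~\ref{prophypo}. For $F\in\P$ depending on $\Lambda'$, we have $\E[\Phi LF]=0$ and $\E[\Phi SF]=\ell(SF)$. That is,
\begin{equation}\label{weak}
\gamma\sum_{x=-n}^{n-1}\E[\xi_xY_xF]=\E[\Phi\,BF].
\end{equation}
Let $\Phi'$ and $\zeta_x$ be the conditional expectations of $\Phi$ and $\xi_x$ given the sites of $\Lambda'$. Then $Y_x\Phi'=\zeta_x$ weakly, for $x,x+1\in\Lambda'$.

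For $x\in\Lambda'$, let $\Phi'_x$ be the part of $\Phi'$ that is odd in $p_x$. A function $g\in\P$ that is odd in $p_x$ equals $Y_x\tilde g$ with $\|\tilde g\|\leq\|g\|$. Therefore
\begin{equation}\label{odd}
\|\Phi'_x\|\leq\|\xi\|,\qquad\|\zeta_x\|\leq\|\xi\|.
\end{equation}

{\bf Step 1:} {\em The cutoff.}
Let $\mu'$ be the marginal of $\mu$ on $\Lambda'$. It is a Gibbs measure whose potential $\V'$ has a tridiagonal Hessian, bounded uniformly in $n$ (Appendix~\ref{appG}). On $L^2(\mu')$ define
\[ \N=\sum_{x\in\Lambda'}e^{|x|}\bigl(\pa_x^*\pa_x+\pa_{p_x}^*\pa_{p_x}\bigr),\qquad R_s=(1+e^{-s}\N)^{-1}. \]
One may think of $R_s$ as a soft conditional expectation onto the sites $|x|\leq s$. It will be used in the manner of Nelson's commutator theorem~\cite[Section~X.5]{RS}.

Polynomials in $p$ with coefficients in $C_c^\infty$ form a core for $\N$. By Bochner's identity the domain of $\N$ is contained in $H^2(\mu')$. So by~\eqref{force}, $B$ and $Y_x$ are continuous from that domain into $L^2(\mu)$. We may therefore take $F=R_s\Phi'$ in~\eqref{weak}.

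For $f\in L^2(\mu')$ put
\[ \beta_{s,x}(f)=e^{|x|-s}\bigl(\|\pa_xR_sf\|^2+\|\pa_{p_x}R_sf\|^2\bigr),\qquad\beta_s(f)=\sum_x\beta_{s,x}(f). \]
Since $\beta_s(f)=\<f,e^{-s}\N R_s^2f\>$, the spectral theorem gives
\begin{equation}\label{LP}
\beta_s(f)\leq\|f\|^2,\qquad\int_\R\beta_s(f)\,ds\leq\|f\|^2.
\end{equation}
We abbreviate $b_{s,x}=\sum_{|y-x|\leq1}\beta_{s,y}(\Phi')$.
\medskip

{\bf Step 2:} {\em The edges.}
Let $B'$ be the Hamiltonian vector field associated with $\V'$. It is antisymmetric in $L^2(\mu')$. The functions $(B-B')F$, $Y_{-n}F$ and $Y_{n-1}F$ are combinations of the two derivatives $\pa_{p_x}F$, $|x|=n-1$. Their coefficients have bounded conditional second moments given the sites of $\Lambda'$. By~\eqref{LP}, for $s\leq n/2$ their contribution to~\eqref{weak} is at most
\[ \var_n=Ce^{-n/4}\,\|\Phi\|\,(\|\Phi\|+\|\xi\|), \]
which is exponentially small.
\medskip

{\bf Step 3:} {\em The Hamiltonian part.}
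We have $\Phi'=F+e^{-s}\N F$, together with $[\pa_{p_x},B']=\pa_x$ and $[\pa_y,B']=-\sum_x\V'_{xy}\pa_{p_x}$. By the antisymmetry of $B'$, first on the core and then by density,
\[ \<\Phi',B'F\>=\sum_xe^{|x|-s}\<\pa_xF,\pa_{p_x}F\>-\sum_{x,y}e^{|y|-s}\<\pa_yF,\V'_{xy}\pa_{p_x}F\>. \]
In each term split $F$ into its even and odd parts in $p_x$. Only the mixed products survive, because there is exactly one derivative $\pa_{p_x}$. The odd part of $F$ is $R_s\Phi'_x$. Hence
\[ |\<\Phi',B'F\>|\leq C\sum_x\beta_s(\Phi'_x)^{1/2}\,b_{s,x}^{1/2}. \]

{\bf Step 4:} {\em The noise.}
Let $x,x+1\in\Lambda'$. From $Y_x=T(\pa_{p_x}^*\pa_{p_{x+1}}-\pa_{p_{x+1}}^*\pa_{p_x})$ we get
\begin{gather*}
[\N,Y_x]=(e^{|x|}-e^{|x+1|})(\pa_{p_x}^*\pa_{p_{x+1}}+\pa_{p_{x+1}}^*\pa_{p_x}),\\
Y_xF=R_s\zeta_x+e^{-s}R_s[\N,Y_x]F.
\end{gather*}
These identities are checked on each space of Hermite polynomials in $p$ of fixed total degree, where $Y_x$ is bounded. Therefore
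\[ \<\zeta_x,Y_xF\>\geq\<\zeta_x,R_s\zeta_x\>-C\beta_s(\zeta_x)^{1/2}\,b_{s,x}^{1/2}. \]

{\bf Step 5:} {\em Conclusion.}
Insert these bounds in~\eqref{weak} and integrate over $n/4\leq s\leq n/2$. By the Cauchy--Schwarz inequality, \eqref{odd} and~\eqref{LP},
\begin{equation}\label{cacc}
\int_{n/4}^{n/2}\sum_x\<\zeta_x,R_s\zeta_x\>\,ds\leq C\sqrt n\,\|\xi\|\,\|\Phi\|+Cn\var_n=o(n^2).
\end{equation}
Suppose $\xi\neq0$. Choose $g\in\P$ with $2\<\xi,g\>-\|g\|^2\geq\|\xi\|^2/2$. For $|x|\leq n/8$, $s\geq n/4$ and $n$ large, the variational formula for the resolvent gives
\[ \<\zeta_x,R_s\zeta_x\>\geq2\<\xi,g\>-\|g\|^2-e^{-s}\<\tau^xg,\N\tau^xg\>\geq\|\xi\|^2/4. \]
The other terms in~\eqref{cacc} are nonnegative. So its left-hand side is at least a positive multiple of $n^2$, a contradiction. This proves Theorem~\ref{thmL}.\qed

\section{The conductivity}

\begin{Prop}\label{propGK}
There is exactly one steady perturbation $\ell^T$ of $\mu_T$ with temperature gradient $1$. Every steady perturbation is a multiple of it, and $\ell^T(J_0)=-\kappa(T)$.
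\end{Prop}

\begin{proof}[Proof of Theorem~\ref{thmGK} and Proposition~\ref{propGK}]
Let $\E^N$ denote expectation under $\mu_T^N$. Let $f=(\lambda-L^*)^{-1}\J$, where $L^*=-B+\gamma S$. This function is shift-invariant and has zero mean. The semigroup preserves $C_c^\infty$, which is therefore a core. So by~\eqref{jY},
\[ \lambda\E^N[f^2]+\gamma N\,\E^N[(Y_0f)^2]=\E^N[f\J]=-N\,\E^N[p_0V'(r_0)\,Y_0f]. \]
Since $\E^N[p_0^2V'(r_0)^2]\leq CT^2$ with $C=C(U,V)$, this quantity lies between $0$ and $CNT^2/\gamma$.

For $h\in\P_0$ and $N$ large, define
\[ \ell_{N,\lambda}(h)=\frac1{T^2}\Bigl(\sum_xx\,\E^N[e_xh]-\E^N[fh]\Bigr), \]
where $x$ runs over an interval of $\Z$ containing the sites of $h$. Since $\hat h\equiv0$, the potential energy does not contribute, the choice of the interval is irrelevant, and $\sum_x\E^N[e_xh]=0$. So $\ell_{N,\lambda}$ satisfies (i). Also
\[ T^2\ell_{N,\lambda}(Y_0g)=-\E^N[(p_0p_1-Y_0f)\,g], \]
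which gives (ii), in $L^2(\mu_T^N)$ and with a uniform constant. Next,
\[ \ell_{N,\lambda}(p_1^2-p_0^2)=1,\qquad \ell_{N,\lambda}(J_0)=-\gamma-\frac{\E^N[f\J]}{NT^2}. \]

Suppose that $LF\in\P_0$. By~\eqref{cons}, $L^*\sum_{|x|\leq m}xe_x$ equals $-\sum_{|x|<m}j_x$ plus boundary terms, which are orthogonal to $F$ for $m$ large. Since $L^*f=\lambda f-\J$,
\[ T^2\ell_{N,\lambda}(LF)=-\lambda\E^N[fF]=-\frac\lambda N\,\E^N\Bigl[f\sum_x\tau^xF\Bigr]=O(\sqrt\lambda). \]
Here we used that $\sum_x\tau^xF$ has variance $O(N)$, by the Poincar\'e inequality.

Thus any pointwise limit point of $\ell_{N,\lambda}$, as $N\to\infty$ and $\lambda\to0$, is a steady perturbation with temperature gradient $1$. By Theorem~\ref{thmL} there is only one. This proves the Proposition, the existence of $\kappa$, and its bounds. The same argument applies when the temperature varies along the sequence and tends to $T$, so $\kappa$ is continuous.

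If $\kappa(T)=\gamma$, then $Y_0f\to0$, so $T^2\ell^T(LF)=-\sum_x\E[j_xF]$ whenever $LF\in\P_0$. Take $F=p_0\V_1-p_1\V_0$. Then $LF\in\P_0$, and integration by parts gives $\sum_x\E[j_xF]=-T^2\E[V''(r_0)]$. By (iii) this forces $V\equiv0$.
\end{proof}

\part{Far from equilibrium}

We now prove Theorem~\ref{thmheat}. The general framework is the entropy method of Guo, Papanicolaou and Varadhan~\cite{GPV}.

\section{A priori estimates}

Fix $C_0>\En_0(\T)$. The event $\{\sum e_x\leq C_0N\}$ is invariant and its probability tends to $1$. We condition on it, which preserves the assumptions.

Fix a final time $t_*$. For a function $g(t,u,\eta)$, possibly depending on $N$, set
\[ \<g\>=\int_0^{t_*}\frac1N\sum_x\E\bigl[g(t,x/N,\tau^x\eta_{N^2t})\bigr]\,dt. \]
To avoid repeated extractions, $\Lim$ denotes the limit in $N$ along a fixed but arbitrary free ultrafilter. The letter $W$ stands for $1+\sum_{|x|\leq m}(p_x^2+q_x^2)$, with $m$ large enough for the functions at hand. A local function has {\em quadratic growth} if $|g|\leq CW$.

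\subsection{Entropy production}
Let $f_t$ be the density of $\eta_{N^2t}$ with respect to $\mu_1^N$. Its entropy decreases at rate $\gamma N^2\sum_x\int|Y_xf_t|^2/f_t\,d\mu_1^N$, and is initially $O(N)$. By integration by parts and the Cauchy--Schwarz inequality,
\begin{equation}\label{ent}
N\,|\<Y_0g\>|\leq C\,\<g^2\>^{1/2}
\end{equation}
for all $g$ smooth in $\eta$, local or not. (One proves this for smooth positive densities, and passes to the limit.)

\subsection{Moments and mixing of energy}
Let $k$ be smooth and $1\leq y<N$. By shift invariance, $\<k(p_0)(e_i-e_{i-1})\>=\<(k(p_0)-k(p_1))e_i\>$. Summing over $2\leq i\leq y$, we get
\begin{equation}\label{tb}
\<k(p_0)e_y\>-\<k(p_0)e_1\>=\Bigl\<Y_0\Bigl(g_k\sum_{i=2}^ye_i\Bigr)\Bigr\>.
\end{equation}
A similar identity compares $e_{-y}$ with $e_{-1}$.

\begin{Lem}\label{lemmom}
$\<e_0^2\>\leq C$. If $k$ is smooth and bounded and $1\leq y\leq N/2$, then
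\[ |\<k(p_0)(e_{\pm y}-e_{\pm1})\>|\leq C_k\,y/N. \]
\end{Lem}

\begin{proof}
Take $k(p)=p^2$ in~\eqref{tb} and average over $y$. By~\eqref{ent} and the bound $\sum e_i\leq C_0N$,
\[ \tfrac12\<p_0^2p_1^2\>\leq\<p_0^2e_1\>\leq C+C\<p_0^2p_1^2\>^{1/2}. \]
So $\<p_0^2p_1^2\>\leq C$. Next, $p_0^4=3p_0^2p_1^2+Y_0(p_0^3p_1)$ and $p_0^2\leq CN$, so~\eqref{ent} gives $\<p_0^4\>\leq C$.

If $F$ is smooth and local with $|F|\leq CW^2$, then $N^{-1}\sum_x|\tau^xF|\leq CN$. So Dynkin's formula gives
\begin{equation}\label{dyn}
\<LF\>=O(1/N).
\end{equation}
For $F=p_0q_0^3$ this reads $\<q_0^3\V_0\>=\<3p_0^2q_0^2-2\gamma p_0q_0^3\>+O(1/N)$. On the other hand,
\[ \<q_0^3\V_0\>=\<q_0^3U'(q_0)+(q_1^3-q_0^3)V'(r_0)\>\geq c\<q_0^4\>. \]
Hence $\<q_0^4\>\leq C$. The last assertion now follows from~\eqref{tb} and~\eqref{ent}.
\end{proof}

\subsection{Local equilibrium}
By Lemma~\ref{lemmom} there is a finite measure $P$ on the triples $(t,u,\eta)$, with $\eta$ indexed by $\Z$, such that $\Lim\<g\>=\int g\,dP$ for all continuous local $g$ of quadratic growth. It is shift-invariant and has finite fourth moments.

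\begin{Lem}\label{lemob}
$P=\int\sigma(dt\,du\,dT)\,\mu_T(d\eta)$, where $\sigma$ has marginal $dt\,du$ and $\int T^2d\sigma<\infty$.
\end{Lem}

\begin{proof}
The argument is classical; compare~\cite{FFL}. By~\eqref{ent}, $P$ is invariant under all rotations of finitely many momenta. By Schoenberg's theorem~\cite{Sch}, $T_n=n^{-1}\sum_{y=1}^np_y^2$ converges almost surely to some $T$. Given $(t,u,q,T)$, the momenta are independent centered Gaussians of variance $T$.

Let $F=\chi(t,u,T_n)\,p_0\,g(q)$, with $g$ local and $\chi,g$ smooth and compactly supported. By Dynkin's formula and~\eqref{ent}, $\int BF\,dP=0$. Discard the terms that are odd in $p_0$ and let $n\to\infty$. This gives
\[ \int\chi(t,u,T)\,(T\pa_0g-g\V_0)\,dP=0. \]
So the conditional law of $\eta$ given $(t,u,T)$ is $\mu_T$, by the characterization in Appendix~\ref{appG}. Finally $3\int T^2d\sigma=\int p_0^4\,dP$.
\end{proof}

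Let $\phi$ be a weight, possibly random, that is bounded and Lipschitz in $u$, uniformly in $N$. In $\<\phi g\>$ we may replace $g$ by $n^{-1}\sum_{i<n}\tau^ig$, with an error $O(n/N)$. Let $N\to\infty$, then $n\to\infty$. The ergodic theorem gives, for $g$ continuous and local,
\begin{equation}\label{ob}
|\Lim\<\phi g\>|\leq
\begin{cases}
\sup|\phi|\ \|\bar g\|_{L^1(\sigma)}&\text{if $g$ has quadratic growth,}\\
\Lim\<\phi^2\>^{1/2}\,\|\bar g\|_{L^2(\sigma)}&\text{if $g$ is bounded.}
\end{cases}
\end{equation}

\section{Fourier's law in weak form}

Consider a weight
\[ G(t,u)=(\Gamma_1*\pi^N_t)(u)+G_0(t,u). \]
Here $\Gamma_1\in C^\infty(\T)$, and $G_0$ is deterministic, Lipschitz in $t$, with bounded derivatives of all orders in $u$. In the average $\<Gg\>$, the weight $G(t,x/N)$ multiplies $\tau^xg$. Let $(k_i)$ be the sequence given by Lemma~\ref{lemW} for the function $\kappa$.

\begin{Prop}\label{propF}
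$\displaystyle \Lim N\<G\,J_0\>=\lim_{i\to\infty}\Lim\<\pa_uG\;k_i(p_0)\>$.
\end{Prop}

\begin{proof}
{\bf Step 1:} {\em The first-order correction.}
We have $|Y_xG|\leq CN^{-2}|p_xp_{x+1}|$. So by~\eqref{ent}, for $g$ smooth, local and of quadratic growth,
\[ |\Lim N\<G\,Y_0g\>|\leq C\Lim\<g^2\>^{1/2}. \]
For bounded $g$ the right-hand side is $C\|g\|_{L^2(P)}$. Hence there is $\xi=\xi(\eta)$ in $L^2(P)$ such that the {\em defect}
\[ d_x(g)=\Lim N\<G\,Y_xg\>+\int\xi_x\,g\,dP,\qquad\xi_x=\tau^x\xi, \]
vanishes for $x=0$ and $g$ bounded. Shifting $G$ by $1/N$ changes it by $1/N$ times a weight of the same kind, so $d_x(\tau^xg)=d_0(g)$. By truncation,
\begin{equation}\label{def}
|d_x(g)|\leq C\lim_{M\to\infty}\Lim\<g^2\,1_{W>M}\>^{1/2}.
\end{equation}
In particular $d_x(g)=0$ if $g=o(W)$ as $W\to\infty$.
\medskip

{\bf Step 2:} {\em If $F$ is smooth and local, and $F$ and all $Y_xF$ have quadratic growth, then}
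\begin{equation}\label{GLF}
\Lim N\<G\,LF\>=0.
\end{equation}
By Dynkin's formula, $N\<L(GF)\>=O(1/N)$. Also $N\<Y_xG\,Y_xF\>=O(1/N)$. It remains to consider $\<F\cdot NLG\>$. By~\eqref{cons},
\[ NLG=-\frac1N\sum_y\Gamma_1'(u-y/N)\,j_y+O(1/N). \]
This is uniformly bounded. Since $\bar j_0=0$, block averaging as in~\eqref{ob} shows that it tends to $0$ in mean, hence in mean square. As $\<F^2\>\leq C$, \eqref{GLF} follows.
\medskip

{\bf Step 3:} {\em $\xi$ defines a steady perturbation of $\mu_T$, for $\sigma$-almost every $T>0$.}
Consider a relation $LF=\sum_xY_xg_x$, with $F$ and the finitely many $g_x$ in $\P$. Let $\chi\in C_c^\infty(\R)$ and
\[ H_n=\sum_{|x|\leq n}\Bigl(\frac{p_x^2}2+U(q_x)\Bigr)+\sum_{x=-n-1}^nV(r_x),\qquad\chi_n=\chi\Bigl(\frac{H_n}{2n}\Bigr). \]
For $n$ large,
\[ L(\chi_nF)=\sum_xY_x(\chi_ng_x)+F\,B\chi_n+\gamma\sum_{x\in\{-n-1,\,n\}}Y_x(F\,Y_x\chi_n). \]
We have $BH_n=p_{n+1}V'(r_n)-p_{-n-1}V'(r_{-n-1})$. Moreover $p_{n+1}=Y_{n+1}p_{n+2}$ and $Y_{n+1}H_n=0$, and likewise on the left. So the last two terms make up four terms $Y_x\tilde g_x$, with
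\[ |\tilde g_x|\leq Cn^{-1}\,|F|\,1_{H_n\leq Mn}\,\tau^xW, \]
where $M$ depends only on $\chi$.

For fixed $n$, the functions $\chi_nF$ and $\chi_ng_x$ are bounded. The $\tilde g_x$ grow at most linearly, because $V'^2\leq CV$. So there is no defect, and~\eqref{GLF} gives
\[ \sum_x\int\xi_x\,\chi_ng_x\,dP=-\sum_x\int\xi_x\,\tilde g_x\,dP. \]
Now let $n\to\infty$. Chebyshev's inequality for the momenta gives
\[ \mu_T(H_n\leq Mn)\leq e^{2Mn}(1+2T)^{-n}. \]
So for $n$ large, the $L^2(\mu_T)$ norms of $\chi_ng_x$ and $n\tilde g_x$ are bounded uniformly in $n$ and $T$. By the ergodic theorem and dominated convergence,
\[ \int\chi(\bar e(T))\Bigl(\sum_x\int\xi_xg_x\,d\mu_T\Bigr)d\sigma=0. \]
Since $\chi$ is arbitrary, $\sum_x\int\xi_xg_x\,d\mu_T=0$ for almost every $T$.

For a given support and degree of growth, the families $(g_x)$ form a separable set in a polynomially weighted uniform norm. So one null set serves for all relations. Outside it, the formula $\ell_T(Y_xg)=-\int\xi_xg\,d\mu_T$ defines a linear form on $\P_0$ (take $F=0$), and this form is a steady perturbation.

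By Proposition~\ref{propGK},
\begin{equation}\label{alpha}
\ell_T=\alpha(T)\,\ell^T,\qquad\alpha(T)=\int\xi\,p_0p_1\,d\mu_T.
\end{equation}
Here $\alpha\in L^1(\sigma)$, since $|\alpha|\leq T\|\xi\|_{L^2(\mu_T)}$. An atom of $\sigma$ at $T=0$ is harmless: the identity $\sum_x\int\xi_xg_x\,d\mu_0=0$ holds there too, and the functions $p_0V'(r_0)$, $p_0p_1$, $g_k$ vanish at the origin.

Let $h=\sum Y_xg_x$, with $g_x\in\P$ of quadratic growth. Then $d(h)=\sum d_x(g_x)$ depends only on $h$, and $d(\tau h)=d(h)$. Moreover $d(h)=0$ if $h=LF$ with $F\in\P$ as in Step~2.
\medskip

{\bf Step 4:} {\em Gradients.}
Let $k$ be smooth and bounded. By summation by parts and Lemma~\ref{lemk},
\begin{equation}\label{grad}
-\Lim\<\pa_uG\;k(p_0)\>=\Lim N\<G\,(k(p_1)-k(p_0))\>=\int\bar k'\alpha\,d\sigma.
\end{equation}
Apply this to the sequence given by Lemma~\ref{lemW} for the constant function $1$. By~\eqref{ob}, identity~\eqref{grad} then extends to $k(p)=p^2$. In other words $d(p_1^2-p_0^2)=0$. Applying~\eqref{grad} to $(k_i)$ instead, we get
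\[ \lim_i\Lim\<\pa_uG\;k_i(p_0)\>=-\int\kappa\alpha\,d\sigma. \]
On the other hand, by~\eqref{alpha} and Proposition~\ref{propGK},
\[ \Lim N\<GJ_0\>=-\int\kappa\alpha\,d\sigma+d(j_0). \]

{\bf Step 5:} {\em Large energies carry no current: $d(j_0)=0$.}
If $V'(s)=o(|s|)$, this follows from~\eqref{jY} and~\eqref{def}. So assume that $U''\to\omega^2>0$ and $V''\to a\geq0$ at infinity. Let
\[ (\mathsf Mq)_y=\omega^2q_y-a(q_{y+1}-2q_y+q_{y-1}),\qquad \mathsf c(y)=d(p_0q_y). \]
Since $p_0q_y=Y_0(p_1q_y)$, the sequence $\mathsf c$ is well defined and bounded. It is odd, since $L(q_0q_y)=p_0q_y+p_yq_0$.

For $y\geq1$, take $F=p_0\V_y-p_y\V_0$. Then $LF=-2\gamma F+h$, where $h=p_0B\V_y-p_yB\V_0$. We claim that $d(h)=0$.

The harmonic part of $h$ is
\[ p_0(\mathsf Mp)_y-p_y(\mathsf Mp)_0=-a(\tau-1)(p_{-1}p_y-p_0p_{y-1}). \]
Its defect vanishes by shift invariance, together with Step~4 when $y=1$.

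The rest of $h$ is a sum of six terms $\pm\varphi(s)\,\dot s\,p_z$. Here $\dot s=Bs$, and $\varphi$ is $U''-\omega^2$ or $V''-a$. Either $z=0$ and $s\in\{q_y,r_y,r_{y-1}\}$, or $z=y$ and $s\in\{q_0,r_0,r_{-1}\}$. There are two cases.

- If $\dot s$ does not involve $p_z$, let $z'$ be the neighbor of $z$ on the side opposite to $s$. The term is then $\pm Y(\varphi(s)\dot s\,p_{z'})$, where $Y$ is attached to the bond $\{z,z'\}$.

- Otherwise $y=1$ and $s=r_0$. The two terms of this kind add up to $\varphi(r_0)(p_1^2-p_0^2)=Y_0(\varphi(r_0)\,\dot r_0^2/2)$.

In both cases we are left with terms $Y_xg$ where $g^2\leq C\varphi(s)^2\,\dot s^2\,W$. Apply~\eqref{dyn} to the function $\dot s\,W^{3/2}\arctan s$. Its image under $L$ is $\dot s^2W^{3/2}/(1+s^2)$, plus a local function of at most quartic growth. So by Lemma~\ref{lemmom},
\[ \Bigl\<\frac{\dot s^2\,W^{3/2}}{1+s^2}\Bigr\>\leq C. \]
Therefore, for all $R$,
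\[ \<g^21_{W>M}\>\leq C(1+R^2)M^{-1/2}+C\sup_{|s|>R}\varphi(s)^2. \]
Let $M\to\infty$, then $R\to\infty$. By~\eqref{def}, the claim follows.

As a consequence $d(F)=0$. Since $\V_y-(\mathsf Mq)_y=o(W^{1/2})$, this reads $(\mathsf{Mc})(y)=(\mathsf{Mc})(-y)$. As $\mathsf c$ is odd, $\mathsf{Mc}=0$ on $\Z$. But $\mathsf M$ is injective on bounded sequences, so $\mathsf c=0$. Finally $d(j_0)=-a\,d(p_1r_0)=0$.
\end{proof}

\section{Proof of Theorem~\ref{thmheat}}

We conclude by an $H^{-1}$ estimate. Let $\rho\in C_c^\infty(-1,1)$ be an even probability density with nonnegative Fourier transform, and let $\rho_\var=\var^{-1}\rho(\cdot/\var)$. Let $\Gamma$ have zero mean on $\T$ and solve $-\Gamma''=\rho_\var-1$. Put
\[ m_t=\pi^N_t-\En_t,\qquad Q=\Gamma*m_t,\qquad D_\var(t)=\int_\T Q\,dm_t. \]
Then $D_\var\geq0$. For $\var$ small, $D_\var$ controls the square of any given nonzero Fourier mode of $m_t$, with a constant independent of $\var$. The zero mode is conserved and tends to $0$. So it suffices to show that
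\begin{equation}\label{last}
\limsup_{\var\to0}\ \Lim\E[D_\var(t_*)]\leq0.
\end{equation}

The weight $G=\pa_uQ$ has the form required in Proposition~\ref{propF}. Also $\pa_uG=-\rho_\var*m_t$, up to the negligible zero mode. Apply Dynkin's formula to $D_\var$. The initial term tends to $0$. The It\^o correction is $O(\<p_0^2p_1^2\>/N)$. By~\eqref{cons}, the drift of $\pi^N$ contributes
\[ 2N\<GJ_0\>+\<\pa_uG\,J_0\>+O(1/N), \]
and the middle term tends to $0$ by~\eqref{ob}. Using Proposition~\ref{propF} and~\eqref{heat}, we obtain
\begin{multline*}
\tfrac12\Lim\E[D_\var(t_*)]=-\lim_{i}\Lim\<(\rho_\var*m_t)\,k_i(p_0)\>\\
+\Lim\E\int_0^{t_*}\!\!\int_\T(\rho_\var*m_t)\,\K(\En)\,du\,dt.
\end{multline*}

By Lemma~\ref{lemmom}, $\Lim\<(\rho_\var*m_t)^2\>$ is bounded independently of $\var$. Moreover $\bar k_i\to\K\circ\bar e$ in $L^2(\sigma)$. So by~\eqref{ob}, the limit in $i$ is uniform in $\var$, and we may let $\var\to0$ first.

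Again by Lemma~\ref{lemmom}, and since $e_{\pm1}$ is independent of $p_0$ under $\mu_T$,
\[ \Lim\<(\rho_\var*\pi^N_t)\,k_i(p_0)\>=\int\bar e\,\bar k_i\,d\sigma+O_i(\var). \]
The two mixed terms pair $k_i(p_0)$ and $e_0$ with the deterministic weights $\rho_\var*\En$ and $\rho_\var*\K(\En)$. These weights converge in $L^2$, and can be approximated there by continuous functions. So Lemmas~\ref{lemmom} and~\ref{lemob} identify the limits. Letting $\var\to0$ and then $i\to\infty$, we find that the left-hand side of~\eqref{last} equals
\[ -2\int\bigl(\bar e(T)-\En(t,u)\bigr)\bigl(\K(\bar e(T))-\K(\En(t,u))\bigr)\,d\sigma. \]
This is nonpositive because $\K$ is increasing. Since the ultrafilter was arbitrary, the proof is complete.\qed

\section{Discussion and open problems}

The noise is essential here, and nothing is claimed about the limit $\gamma\to0$. Three other questions seem closer at hand.
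\smallskip

- {\em Quartic potentials.} Bounded Hessians are used in Part~II, notably in the commutator estimate. In Part~III the square of the current would no longer be controlled by $e_0^2$.
\smallskip

- {\em Random flips of the velocities.} Step~3 of Section~\ref{seccomm} uses only parity in each momentum. What is missing for this weaker noise is a substitute for Propositions~\ref{propp} and~\ref{prophypo}.
\smallskip

- {\em Chains between two heat baths.} Theorem~\ref{thmL} is local, so it is equally relevant to the steady state of such chains. The obstacle is an analogue of Lemma~\ref{lemmom} when the total energy is not conserved.

\appendix
\section{Toolbox}

\subsection{Gibbs measures}\label{appG}
The following facts are classical consequences of the uniform convexity of $\V$; see~\cite{BL,HS}.
\smallskip

- For $T\geq0$, exactly one shift-invariant law of $q$ with finite second moment satisfies $T\,\E[\pa_0g]=\E[g\V_0]$ for all local test functions $g$. Its product with Gaussian momenta of variance $T$ is $\mu_T$. Under $\mu_T$, the positions form an ergodic Markov chain.

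- The $k$-th moments of $q_0$ under $\mu_T$ and $\mu_T^N$ are $O(T^{k/2})$. If $T_N\to T$, then $\mu^N_{T_N}\to\mu_T$ locally.

- These measures, and their marginals and conditional laws, satisfy the Poincar\'e inequality with constant $CT$. Applying it to $\V$ shows that $1/2\leq d\bar e/dT\leq C$, in the sense of Lipschitz functions.
\smallskip

By the Markov property, the potential $\V'$ of Section~\ref{seccomm} consists of the terms of $\V$ internal to $\Lambda'$, plus a function of each end position. At the right end, this function has first derivative $-\E[V'(r_{n-1})\,|\,q_{n-1}]$ and second derivative
\[ \E[V''(r_{n-1})\,|\,q_{n-1}]-T^{-1}\,{\rm Var}\bigl(V'(r_{n-1})\,|\,q_{n-1}\bigr). \]
The conditional variance is bounded, by the Poincar\'e inequality. This also bounds the coefficients of $B-B'$.

Integration by parts gives $\E[g^2\V_x^2]=T\,\E[2g\,\pa_xg\,\V_x+g^2\V_{xx}]$, and similarly for $p_x$. Hence, as in~\cite{Vi},
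\begin{equation}\label{force}
\|g\,\V_x\|\leq C(\|g\|+\|\pa_xg\|),\qquad\|g\,p_x\|\leq C(\|g\|+\|\pa_{p_x}g\|).
\end{equation}

\subsection{A Helmholtz decomposition}
We use the notation of the proof of Proposition~\ref{prophypo}. For an antisymmetric array $(\psi_{xy})_{x,y\in\Lambda}$, let $(\curl_\th\psi)_x=\sum_y(\th\pa_y-\V_y)\psi_{xy}$. The operators $\th\pa_y-\V_y$ commute with each other, so $\dv_\th\curl_\th=0$.

\begin{Lem}\label{lemH}
Every field $w$ can be written $w=\nabla u+\curl_T\psi$, where $u$ and $\psi_{xy}$ are functions of $q_{\Lambda^+}$ in $\P$, and $\|\nabla\psi\|_1\leq C_n\|w\|_1$.
\end{Lem}

\begin{proof}
We solve the Helffer--Sj\"ostrand equation $(-\D+\nabla^2\V)z=w$. Let $X_t(q)$ be the diffusion with generator $\D$, and set
\[ z_x=\int_0^\infty\E\bigl[w(X_t)\cdot\pa_xX_t\bigr]\,dt, \]
the expectation being over the Brownian motion. By (H1), all derivatives of $X_t$ in $q_{\Lambda^+}$ are bounded, and those that include a direction in $\Lambda$ decay exponentially in $t$. The moments of $X_t$ grow polynomially in $q$, uniformly in $t$. So $z$ is a field, and it solves the equation.

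Put $u=-\dv_Tz$ and $\psi_{xy}=\pa_xz_y-\pa_yz_x$. Commuting derivatives,
\[ \curl_T\psi=\nabla\dv_Tz+(\nabla^2\V)z-\D z=w-\nabla u. \]
The energy estimate and Bochner's identity give $\|z\|+\|\nabla z\|+\|\nabla^2z\|\leq C_n\|w\|$. For $y\in\Lambda^+$, the field $\pa_yz$ solves the same equation with right-hand side
\[ \pa_yw-\sum_{x\in\Lambda}\V_{xy}\pa_xz-(\pa_y\nabla^2\V)z. \]
So $\|\nabla^2\pa_yz\|\leq C_n\|w\|_1$.
\end{proof}

\subsection{Approximation of functions of the temperature}

\begin{Lem}\label{lemW}
Let $b$ be bounded and continuous on $(0,\infty)$. There are smooth bounded functions $k_i$ on $\R$ such that $\bar k_i(0)=0$, $|\bar k_i'|\leq C$, and $\bar k_i'\to b$ pointwise on $(0,\infty)$.
\end{Lem}

\begin{proof}
The mean of $\cos(\sqrt{2m}\,p_0)$ is $e^{-mT}$, so $\bar k$ can be any polynomial in $e^{-T}$. Truncate $b$ to a continuous, compactly supported $b_i$ that equals $b$ on $[1/i,i]$. Approximate $e^Tb_i(T)$ uniformly within $1/i$ by a polynomial in $e^{-T}$. Multiply by $e^{-T}$ and integrate from $0$.
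\end{proof}

\end{document}
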